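\documentclass[11pt,leqno]{article}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath}
\title{Classification of Riemannian symmetric spaces of infinite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\K{\mathbb{K}}
\def\g{\mathfrak{g}}
\def\fk{\mathfrak{k}}
\def\fu{\mathfrak{u}}
\def\fa{\mathfrak{a}}
\def\fj{\mathfrak{j}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}

\numberwithin{equation}{section}

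\begin{document}
\maketitle
\begin{abstract}
Riemannian symmetric spaces modelled on a Hilbert space were classified by Kaup in the hermitian case, and by Duchesne when the curvature operator has a fixed sign. We classify their Lie triple systems, and hence the simply connected spaces, with no additional assumption.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
The problem of extending \'E.\ Cartan's classification of symmetric spaces to Hilbert manifolds dates from the work of de la Harpe, and has been approached through both Lie and Jordan theory (\cite{dH}, \cite{Ka}, \cite{Nh1}, \cite{CM}, \cite{D}).

Recall that a {\it Riemannian symmetric space} is a connected Hilbert manifold $M$ with a Riemannian metric, defining the topology of the tangent spaces, such that every point is fixed by an isometry with differential $-1$ at this point. The curvature tensor $R$ of $M$ is parallel. Hence a tangent space $T$, with $[x,y,z]=-R(x,y)z$, is a real Hilbert space with a bounded trilinear bracket which satisfies the following axioms:
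\begin{itemize}
\item[(T1)] $[x,y,z]=-[y,x,z]$;
\item[(T2)] $[x,y,z]+[y,z,x]+[z,x,y]=0$;
\item[(T3)] each operator $D(x,y):z\mapsto [x,y,z]$ is a derivation of the bracket;
\item[(T4)] each operator $D(x,y)$ is skew-adjoint.
\end{itemize}
We call such a $T$ a {\it Riemannian triple system}. A simply connected $M$ is determined by $T$ up to isometry (\cite{Kl}, see also \cite{D}). As for any curvature tensor, (T1), (T2) and (T4) imply
\begin{equation}
\langle [x,y,z],w\rangle=\langle [z,w,x],y\rangle .
\label{pair}
\end{equation}
The sectional curvature of an orthonormal pair $x,y$ is $\langle [x,y,x],y\rangle$. The {\it curvature operator} is called non-negative (resp.\ non-positive) if all finite sums
\begin{equation}
\sum_{i,j}\langle [x_i,y_i,x_j],y_j\rangle
\label{operator}
\end{equation}
are non-negative (resp.\ non-positive). If, in addition, the {\it center} $\{z~|~[T,T,z]=0\}$ is zero, then $T$ is said to be of {\it compact} (resp.\ {\it non-compact}) {\it type}. If the bracket is zero, $T$ is called {\it flat}.

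Cartan's classification begins with the splitting of a finite-dimensional $T$ into a flat part, a part of compact type and a part of non-compact type. The splitting comes from the Killing form, which is not available in infinite dimension. The simplest example is the unit sphere, for which
$$[x,y,z]=\langle x,z\rangle y-\langle y,z\rangle x,$$
so that the operator $y\mapsto[x,y,x]$ has infinite trace for $x\neq 0$.

To our knowledge, all earlier classifications make an assumption which replaces this step. Kaup \cite{Ka} classified the hermitian symmetric Hilbert manifolds by means of their Jordan triple systems, and Neher \cite{Nh1} treated Jordan triple systems on real and complex Hilbert spaces. Calder\'on Mart\'{\i}n and Mart\'{\i}n Gonz\'alez \cite{CM} classified the Lie triple systems which are odd parts of $\Z/2\Z$-graded $L^*$-algebras, and left the existence of such an envelope open. The closest work is that of Duchesne \cite{D}, who constructed the envelope when the curvature operator has a fixed sign, and classified the separable spaces with this property. He asked whether Cartan's splitting holds in general, pointing out that this would complete the classification.

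Our first result, part $(a)$ of Theorem \ref{main}, is that the splitting always holds. Our second result, parts $(b)$ and $(c)$ of the same theorem, is the resulting classification. Every Riemannian triple system, separable or not, is a Hilbert sum of a flat system and of simple ones, and the infinite-dimensional simple ones form ten dual pairs of series of Hilbert--Schmidt operators. It follows that the $L^*$-envelope always exists, and that a symmetric space of non-positive sectional curvature has non-positive curvature operator.

We use the language of the paper of Cantarini and Kac \cite{CK}, which builds on \cite{P}. There a trilinear bracket is turned into a ``physical'' one, anti-linear in the middle argument, and the latter is written as
\begin{equation}
\{a,b,c\}=[[a,\sigma(b)],c],
\label{physical}
\end{equation}
where $\sigma$ is an anti-linear automorphism of a $\Z$-graded Lie superalgebra which reverses the grading. We apply (\ref{physical}) to the complexification of $T$. The gain is that, while $[z,z,z]$ is always zero, the equation $\{z,z,z\}=\lambda z$ can have non-zero solutions with $\lambda>0$. Each of them defines a finite $\Z$-grading, reversed by $\sigma$, on the Lie algebra of $T$ (Section \ref{sec2}). For a {\it minimal} solution this grading produces extremal elements, and these produce enough finite-dimensional subsystems for Cartan's splitting to pass to the limit (Section \ref{sec4}).

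The main difficulty is thus the existence of a minimal solution (Section \ref{sec3}). In finite dimension one maximizes the sectional curvature, and the result is Helgason's sphere of maximal curvature \cite{He1}. The function to be maximized is the square of a moment map, whose critical points were studied in \cite{Ns} and \cite{SV}. In our situation the maximum need not be attained. We attain it in an ultrapower, compute the Hessian there from the grading, and deduce that the gradient flow converges in the original space.

Note that minimal tripotents are also the basic tool of \cite{Ka} and \cite{Nh1}, and that the use of extremal elements to build an ideal is familiar from the theory of the socle of a Lie algebra \cite{DFGG}. The passage from a curvature operator of fixed sign to an $L^*$-algebra is due to Duchesne; we include a short proof.

\section{Examples of Riemannian triple systems}\label{sec1}
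We begin with two elementary remarks. By an {\it ideal} of $T$ we mean a subspace invariant under all $D(x,y)$, and we call $T$ {\it simple} if it is not flat and has no closed ideals other than $0$ and $T$.

\begin{remark}\label{ideals}\em
If $I$ is a closed ideal, then so is $I^\perp$, by (T4). By (\ref{pair}) we have $D(I,I^\perp)=0$, and then $[I,I,I^\perp]=[I^\perp,I^\perp,I]=0$ by (T2). Thus the bracket of $T=I\oplus I^\perp$ is computed componentwise. Conversely, the Hilbert sum of a family of Riemannian triple systems is again such a system, provided that the norms of their brackets are bounded. Note also that the center of $T$ is $[T,T,T]^\perp$.
\end{remark}

\begin{remark}\label{dual}\em
Changing the sign of the bracket of $T$ gives a Riemannian triple system, called the {\it dual} of $T$. It has the same ideals and the same subsystems as $T$. Duality exchanges the compact and the non-compact type.
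\end{remark}

The following examples are those of \cite{dH}. Here $\K=\R$, $\C$ or $\HH$, and the scalar product is $\langle x,y\rangle=\re\tr(x^*y)$.

\begin{example}\label{groups}\em
Let $\cH$ be a Hilbert space over $\K$. The Lie algebra of skew-adjoint Hilbert--Schmidt operators on $\cH$, with $[x,y,z]=[[x,y],z]$, is a Riemannian triple system, which we denote by $\fu_2(\cH)$. The sum (\ref{operator}) equals $\|\sum_i[x_i,y_i]\|^2$, hence $\fu_2(\cH)$ and all its closed subsystems have non-negative curvature operator.
\end{example}

\begin{example}\label{grassmann}\em
Let $\cH_1$, $\cH_2$ be non-zero Hilbert spaces over $\K$. We denote by $M(\cH_1,\cH_2)$ the space of Hilbert--Schmidt operators from $\cH_1$ to $\cH_2$ with the bracket
\begin{equation}
[x,y,z]=(yx^*-xy^*)z+z(x^*y-y^*x).
\label{rect}
\end{equation}
The map $x\mapsto\left(\begin{smallmatrix}0&-x^*\\ x&0\end{smallmatrix}\right)$ embeds it in $\fu_2(\cH_1\oplus\cH_2)$, doubling the scalar product. The corresponding spaces are the Grassmannians; for $\cH_1=\R$ we recover the bracket of the sphere.
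\end{example}

\begin{example}\label{symalt}\em
Let $\cH$ be a complex Hilbert space, and let $x^t$ be the transpose of $x$ in a fixed orthonormal basis. The operators with $x^t=x$ (resp.\ $x^t=-x$) form a closed subsystem of $M(\cH,\cH)$, which we denote by $Sym(\cH)$ (resp.\ $Alt(\cH)$).
\end{example}

\begin{example}\label{herm}\em
Let $\cH$ be a Hilbert space over $\R$ or $\HH$. We denote by $Herm(\cH)$ the space of self-adjoint Hilbert--Schmidt operators on $\cH$ with $[x,y,z]=-[[x,y],z]$. (Over $\C$ the same definition gives a system isomorphic to $\fu_2(\cH)$.)
\end{example}

We can now state the classification.

\begin{theorem}\label{main}
Let $T$ be a Riemannian triple system.
\begin{itemize}
\item[(a)] $T=T_0\oplus T_+\oplus T_-$ is the orthogonal sum of its center $T_0$, a closed ideal $T_+$ of compact type and a closed ideal $T_-$ of non-compact type.
\item[(b)] $T_+$ and $T_-$ are Hilbert sums of simple closed ideals.
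\item[(c)] Up to isomorphism, duality and rescaling of the scalar product, every simple Riemannian triple system is one of the following:
\begin{itemize}
\item[-] finite-dimensional: the systems of Cartan's irreducible symmetric spaces of compact type;
\item[-] infinite-dimensional:
\begin{itemize}
\item[(i)] $\fu_2(\cH)$, $\K=\R,\C,\HH$;
\item[(ii)] $M(\cH_1,\cH_2)$, $\K=\R,\C,\HH$;
\item[(iii)] $Sym(\cH)$ and $Alt(\cH)$, $\K=\C$;
\item[(iv)] $Herm(\cH)$, $\K=\R,\HH$.
\end{itemize}
\end{itemize}
\end{itemize}
\end{theorem}
{\bf Proof.} By Theorem \ref{dense} of Section \ref{sec4}, which rests on Theorems \ref{grading} and \ref{existence}, the system $T$ has a dense subsystem in which every finite set generates a finite-dimensional subsystem. Proposition \ref{splitting} derives $(a)$ from this property. Applying Proposition \ref{compact} to $T_+$ and to the dual of $T_-$, we get $(b)$ and $(c)$.
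\hfill$\Box$

\begin{corollary}\label{spaces}
Let $M$ be a Riemannian symmetric space.
\begin{itemize}
\item[(a)] If the sectional curvature of $M$ is non-positive (resp.\ non-negative), then so is its curvature operator.
\item[(b)] If $M$ is simply connected, then it is isometric to $M_0\times M_+\times M_-$, where $M_0$ is a Hilbert space and $M_+$, $M_-$ are the simply connected symmetric spaces with triple systems $T_+$, $T_-$.
\end{itemize}
\end{corollary}
{\bf Proof.} A non-zero system of compact type is not flat, so it contains a plane of positive curvature. This and the dual statement give $(a)$. For $(b)$ it is enough to see that $M_\pm$ exist. By Remark \ref{envelope}, $T_\pm$ is the $-1$-eigenspace of an involution of a Banach Lie algebra with zero center. Such an algebra is the Lie algebra of a simply connected Banach Lie group $G$ \cite{EK}. We take $M_\pm=G/K$, where $K$ is the identity component of the group of fixed points of the involution; the scalar product of $T_\pm$ is $K$-invariant.
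\hfill$\Box$

\begin{remark}\em
The boundedness of the bracket cannot be dropped. The bounded measurable maps from $[0,1]$ to a simple finite-dimensional system, with the pointwise bracket and the $L^2$ scalar product, satisfy (T1)--(T4), but this system has no minimal closed ideals.
\end{remark}

\section{The physical 3-bracket and its gradings}\label{sec2}
Let $T$ be a Riemannian triple system and let $\fk(T)$ be the real linear span of the operators $D(x,y)$. By (T1)--(T3), the space $\Lie T=\fk(T)\oplus T$ is a Lie algebra, with the commutator on $\fk(T)$ and
$$[X,x]=Xx,\qquad [x,y]=D(x,y)\qquad (X\in\fk(T),~x,y\in T).$$
We extend the scalar product of $T$ to a bilinear form $B$ on $\Lie T$ by setting
$$B(\fk(T),T)=0,\qquad B(X,D(x,y))=\langle Xx,y\rangle .$$
By (\ref{pair}) this form is well defined and symmetric. It is clearly non-degenerate, and it is invariant by (T3) and (T4). The sum (\ref{operator}) equals $B(X,X)$ for $X=\sum_iD(x_i,y_i)$. At this stage nothing is known about the signature of $B$ on $\fk(T)$.

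Let $\g=\fk\oplus U$ be the complexification of $\Lie T$, with complex conjugation $a\mapsto\bar a$. We extend $B$ to $\g$ by bilinearity, so that $U$ is a complex Hilbert space with $(a,b)=B(a,\bar b)$. Let $\theta$ be the automorphism of $\g$ equal to $1$ on $\fk$ and to $-1$ on $U$, and let $\sigma(a)=\theta(\bar a)$. Then $\sigma$ is an anti-linear involution of $\g$, and (\ref{physical}) defines a bounded 3-bracket on $U$, anti-linear in the second argument. It satisfies the fundamental identity of \cite{CK}, though not the anti-commutativity. We put
\begin{equation}
\Phi(a,b,c,d)=(\{a,b,c\},d)=-B([a,\sigma(b)],[c,\sigma(d)]).
\label{Phi}
\end{equation}
Since the complex conjugate of $[a,\sigma(b)]$ is $-[b,\sigma(a)]$, we have
\begin{equation}
\Phi(a,b,c,d)=\Phi(c,d,a,b)=\overline{\Phi(b,a,d,c)}.
\label{sym}
\end{equation}
In particular the function $\varphi(z)=\Phi(z,z,z,z)$ is real. For $z=x+iy$ with $x,y\in T$ we have $[z,\sigma(z)]=2iD(x,y)$, whence
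\begin{equation}
\varphi(x+iy)=4\langle[x,y,x],y\rangle .
\label{sectional}
\end{equation}
For a unit vector $z\in U$ we define two real quadratic forms on the complex orthogonal complement $z^\perp$:
\begin{align*}
A_z(w)&=\Phi(z,z,w,w)+\Phi(w,z,z,w)-\varphi(z)\|w\|^2,\\
Q_z(w)&=A_z(w)+\re\Phi(z,w,z,w).
\end{align*}
Note that $2A_z(w)=Q_z(w)+Q_z(iw)$.

\begin{definition}
A unit vector $z\in U$ is called a tripotent with eigenvalue $\lambda$ if $\{z,z,z\}=\lambda z$ and $\lambda>0$. It is called minimal if, in addition, $A_z\leq 0$ on $z^\perp$.
\end{definition}

Given a tripotent $z$, we set
$$e=\sqrt{2/\lambda}\;z,\qquad f=\sigma(e),\qquad h=[e,f].$$
Then $[h,e]=2e$ and $\sigma(h)=-h$, hence $[h,f]=-2f$. Thus $e,h,f$ span a copy of $sl_2$. We write $E$, $H$, $F$ for $\ad e$, $\ad h$, $\ad f$.

\begin{lemma}\label{sl2}
Let $z$ be a tripotent with eigenvalue $\lambda$.
\begin{itemize}
\item[(a)] The $sl_2$-module $\g$ is a direct sum of irreducible modules of bounded finite dimension. In particular, the eigenspaces of $H$ form a finite $\Z$-grading $\g=\oplus_j\g_j$, such that $\theta(\g_j)=\g_j$ and $\sigma(\g_j)=\g_{-j}$.
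\item[(b)] Let $U_{n,k}$ be the intersection of $U\cap\g_k$ with the isotypic component of highest weight $n$. Then $U$ is the orthogonal sum of the $U_{n,k}$, and $\sigma(U_{n,k})=U_{n,-k}$. If $w\in z^\perp$ has components $w_{n,k}$, then
\begin{equation}
A_z(w)=\frac{\lambda}{2}\sum_{n,k}c(n,k)\|w_{n,k}\|^2,\qquad c(n,k)=k-2+\frac{(n+k)(n-k+2)}{4}.
\label{hessian}
\end{equation}
\item[(c)] If $A_z(w)<\lambda/2$ for all unit vectors $w\in z^\perp$, then $z$ is minimal.
\end{itemize}
\end{lemma}
{\bf Proof.} Endow $\g$ with the sum of the operator norm on $\fk$ and the norm of $U$. Then the Lie bracket is bounded, so $E,H,F$ are bounded operators. From $[H,E^r]=2rE^r$ we get $r\|E^r\|\leq\|H\|\,\|E^r\|$. Hence $E^r=0$ for $r>\|H\|$, and likewise $F^r=0$. For such an $r$ and $u\in\ker E$ we have
$$0=E^rF^ru=r!\,H(H-1)\cdots(H-r+1)u.$$
The map $E^j$ embeds $\ker E^{j+1}/\ker E^j$ in $\ker E$, shifting $H$ by $2j$. Therefore $H$ satisfies a polynomial equation on $\g$. By the PBW theorem, the associative algebra generated by $E,H,F$ is finite-dimensional, and $(a)$ follows from complete reducibility and $\theta(h)=h$, $\sigma(h)=-h$.

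On the vectors of weight $k$ in the isotypic component of highest weight $n$, the operator $EF$ acts as the integer $(n+k)(n-k+2)/4$. For fixed $k$ this integer is strictly increasing in $n\geq 0$. The commuting operators $H$ and $EF$ preserve $U$, where they are given by
$$Hw=\tfrac{2}{\lambda}\{z,z,w\},\qquad EFw=[[w,f],e]=\tfrac{2}{\lambda}\{w,z,z\}.$$
By (\ref{sym}) they are self-adjoint on $U$, and the $U_{n,k}$ are their joint eigenspaces. This gives the orthogonal decomposition and (\ref{hessian}). Since $\sigma$ exchanges $e$ and $f$, it preserves each isotypic component. This proves $(b)$.

Finally, $z\in U_{2,2}$, so $z^\perp$ is the sum of its intersections with the $U_{n,k}$. Statement $(c)$ follows because the $c(n,k)$ are integers.
\hfill$\Box$

\begin{theorem}\label{grading}
Let $z$ be a minimal tripotent with eigenvalue $\lambda$. Then:
\begin{itemize}
\item[(a)] $U=\C e\oplus U_{1,1}\oplus U_{2,0}\oplus U_{0,0}\oplus U_{1,-1}\oplus\C f$;
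\item[(b)] $\g=\g_{-2}\oplus\g_{-1}\oplus\g_0\oplus\g_1\oplus\g_2$;
\item[(c)] if $w\in z^\perp$ and $\re(w,Xz)=0$ for all $X\in\fk(T)$, then $Q_z(w)\leq-\lambda\|w\|^2$.
\end{itemize}
\end{theorem}
{\bf Proof.} Suppose that $k\geq 0$ and $U_{n,k}\cap z^\perp\neq 0$. Then $c(n,k)\leq 0$ by minimality. Here $n\in\{k,k+2,\dots\}$, and $c(n,k)$ increases with $n$. Since $c(k,k)=2k-2$, $c(3,1)=3$ and $c(4,0)=4$, the pair $(n,k)$ is $(1,1)$, $(2,0)$ or $(0,0)$. Applying $\sigma$ to treat negative $k$, we get $(a)$.

Let $j\geq 3$. By $(a)$, $\g_j\subset\fk$. The operator $F$ is injective on $\g_j$, and it maps $\g_j$ into the sum of the spaces $U_{n,j-2}$ with $n\geq j$, which is zero. Thus $\g_j=0$ and $\g_{-j}=\sigma(\g_j)=0$, proving $(b)$.

If $w\in z^\perp$, then by $(a)$ all weights of $w$ are at most $1$, so that $[z,\sigma(w)]\in\g_1+\g_2$. Since $B(\g_i,\g_j)=0$ for $i+j\neq 0$, formula (\ref{Phi}) gives $\Phi(z,w,z,w)=0$. Hence $Q_z=A_z$.

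Next let $u\in N:=U_{1,1}\oplus U_{2,0}$ and put $Y=[u,f]\in\fk\cap(\g_{-1}+\g_{-2})$. Then $\bar Y=\sigma(Y)$ lies in $\g_1+\g_2$, hence it annihilates $e$ by $(b)$. Therefore the element $X=Y+\bar Y$ of $\fk(T)$ satisfies $Xe=EFu$. Since $EF$ acts as $1$ on $U_{1,1}$ and as $2$ on $U_{2,0}$, it follows that $N\subset\fk(T)z$. As $N$ is a complex subspace, a vector $w$ as in $(c)$ is orthogonal to $N$, and so it lies in $U_{0,0}\oplus U_{1,-1}\oplus\C f$. Now $(c)$ follows from (\ref{hessian}), because $c(0,0)=-2$, $c(1,-1)=-3$ and $c(2,-2)=-4$.
\hfill$\Box$

\section{Existence of minimal tripotents}\label{sec3}
In this section $\Sigma$ denotes the unit sphere of $U$, and we assume that
$$m:=\sup_{z\in\Sigma}\varphi(z)>0.$$
By (\ref{sectional}) this means that $T$ contains a plane of positive curvature. The number $m$ is finite since the bracket is bounded.

\begin{remark}\em
The supremum need not be attained. An example is the Hilbert sum of the systems of the two-dimensional spheres of curvature $1-1/n$, $n\geq 2$.
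\end{remark}

By (\ref{sym}), for $z,w\in U$ and real $t$ we have
\begin{equation}
\begin{split}
\varphi(z+tw)={}&\varphi(z)+4t\re(\{z,z,z\},w)\\
&+2t^2\big(\Phi(z,z,w,w)+\Phi(w,z,z,w)+\re\Phi(z,w,z,w)\big)+O(t^3).
\end{split}
\label{taylor}
\end{equation}

\begin{lemma}\label{maximizer}
If $z\in\Sigma$ and $\varphi(z)=m$, then $z$ is a minimal tripotent with eigenvalue $m$.
\end{lemma}
{\bf Proof.} For $w\in z^\perp$ we have $\varphi(z+tw)\leq m(1+t^2\|w\|^2)^2$. We compare this with (\ref{taylor}). The terms of first order show that $\{z,z,z\}$ is orthogonal to $z^\perp$, hence equal to $mz$. The terms of second order give $Q_z\leq 0$, hence $A_z\leq 0$.
\hfill$\Box$

\medskip

For $z\in\Sigma$ we put
$$v(z)=\{z,z,z\}-\varphi(z)z\in z^\perp .$$
By (\ref{taylor}), $4v$ is the gradient of $\varphi$ on $\Sigma$. If $X\in\fk(T)$, then $\exp(tX)$ is an isometric automorphism of $T$, so it preserves $\Sigma$ and $\varphi$. Consequently
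\begin{equation}
\re(v(z),Xz)=0\qquad\mbox{for all}~z\in\Sigma,~X\in\fk(T).
\label{orbit}
\end{equation}

\begin{lemma}\label{near}
There exists $\delta\in(0,m/2)$ such that every $z\in\Sigma$ with $\varphi(z)>m-\delta$ has the following properties:
\begin{itemize}
\item[(a)] $A_z(w)\leq m/4$ for all unit vectors $w\in z^\perp$;
\item[(b)] $Q_z(v(z))\leq-\frac{m}{2}\|v(z)\|^2$.
\end{itemize}
\end{lemma}
{\bf Proof.} Fix a free ultrafilter $\omega$ on the positive integers. Let $T^\omega$ be the space of bounded sequences $(x_n)$ in $T$, modulo those with $\lim_\omega\|x_n\|=0$. It is a Hilbert space with the scalar product $\lim_\omega\langle x_n,y_n\rangle$. Since the bracket of $T$ is bounded, the termwise bracket is well defined and bounded on $T^\omega$, and it satisfies (T1)--(T4). Thus $T^\omega$ is a Riemannian triple system. Its complexification is the space $U^\omega$ built in the same way from $U$, and its form $\Phi$ is the limit along $\omega$ of the values of $\Phi$ on the terms. In particular the supremum of $\varphi$ on the unit sphere of $U^\omega$ is again $m$.

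Suppose that the lemma is false. Then there are $z_n\in\Sigma$ with $\varphi(z_n)\to m$, such that either $(a)$ fails for all $n$ or $(b)$ fails for all $n$. The vector $z=(z_n)\in U^\omega$ satisfies $\varphi(z)=m$. By Lemma \ref{maximizer}, applied to $T^\omega$, it is a minimal tripotent with eigenvalue $m$.

In the first case, choose unit vectors $w_n\in z_n^\perp$ with $A_{z_n}(w_n)>m/4$. Then $w=(w_n)$ lies in $z^\perp$ and $A_z(w)\geq m/4$, which contradicts minimality.

In the second case $v(z_n)\neq 0$, and we put $w_n=v(z_n)/\|v(z_n)\|$. Then $w=(w_n)$ is a unit vector in $z^\perp$ with $Q_z(w)\geq-m/2$. For any $x=(x_n)$ and $y=(y_n)$ in $T^\omega$, relation (\ref{orbit}) gives
$$\re(w,D(x,y)z)=\lim\nolimits_\omega\re(w_n,D(x_n,y_n)z_n)=0.$$
The operators $D(x,y)$ span $\fk(T^\omega)$. Hence $Q_z(w)\leq-m$ by Theorem \ref{grading}$(c)$, a contradiction.
\hfill$\Box$

\begin{theorem}\label{existence}
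If $T$ contains a plane of positive curvature, then $U$ contains a minimal tripotent.
\end{theorem}
{\bf Proof.} Take $\delta$ as in Lemma \ref{near}, and choose $z(0)\in\Sigma$ with $\varphi(z(0))>m-\delta$. The vector field $v$ is smooth, bounded and tangent to the complete manifold $\Sigma$, so the equation $\dot z=v(z)$ has a solution $z(t)\in\Sigma$ for all $t\geq 0$. Along it we have $\frac{d}{dt}\varphi(z)=4\|v(z)\|^2\geq 0$. Therefore Lemma \ref{near} applies to every $z(t)$.

The derivative of $v$ at $z$ in a direction $w\in z^\perp$ is
$$dv_z(w)=\{z,z,w\}+\{w,z,z\}+\{z,w,z\}-\varphi(z)w-d\varphi_z(w)z,$$
so that $\re(dv_z(w),w)=Q_z(w)$. Hence, by Lemma \ref{near}$(b)$,
$$\frac{d}{dt}\|v(z)\|^2=2Q_z(v(z))\leq-m\|v(z)\|^2 .$$
It follows that $\|\dot z(t)\|\leq \exp(-mt/2)\|\dot z(0)\|$. Thus $z(t)$ converges in norm to some $z_\infty\in\Sigma$, and $v(z_\infty)=0$. Moreover $\lambda:=\varphi(z_\infty)>m-\delta>m/2$, so $z_\infty$ is a tripotent with eigenvalue $\lambda$. By Lemma \ref{near}$(a)$ we have $A_{z_\infty}(w)\leq m/4<\lambda/2$ for all unit vectors $w\in z_\infty^\perp$. By Lemma \ref{sl2}$(c)$, $z_\infty$ is minimal.
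\hfill$\Box$

\section{Classification of Riemannian triple systems}\label{sec4}
In this section we pass from the grading of Theorem \ref{grading} to finite-dimensional subsystems, and then to the list of Theorem \ref{main}. A Lie algebra or a triple system is called {\it locally finite} if each of its finite subsets generates a finite-dimensional subalgebra or subsystem. An element $x$ of a complex Lie algebra $\g$ is called {\it extremal} if $[x,[x,\g]]\subset\C x$. We shall use the following result of Zelmanov and Kostrikin \cite{ZK}, in the form given in \cite{CSUW}.

\begin{proposition}\label{ZK}
A complex Lie algebra generated by finitely many extremal elements is finite-dimensional.
\end{proposition}

\begin{lemma}\label{extremal}
If $z$ is a minimal tripotent, then $e$ is a linear combination of extremal elements of $\g$.
\end{lemma}
{\bf Proof.} By Theorem \ref{grading} we have $\g_2=\C e\oplus\fk_2$, where $\fk_2=\fk\cap\g_2$, and $[x,[x,\g]]=[x,[x,\g_{-2}]]\subset\g_2$ for $x\in\g_2$. If $\fk_2=0$, then $e$ is itself extremal. So let $\fk_2\neq 0$.

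We use the Jordan product on $\g_2$, as in the Tits--Kantor--Koecher construction. For $a,b\in\g_2$ put $L_a=\frac12[a,f]\in\g_0$ and $a\circ b=[L_a,b]$. This product is commutative, since $[\g_2,\g_2]=0$, and $e$ is its unit. We have $\g_{-2}=F^2\g_2$ and $F^2b=2[L_b,f]$. The Jacobi identity gives $[a,F^2b]=4([L_b,L_a]-L_{a\circ b})$, and therefore
\begin{equation}
[a,[a,F^2b]]=4\big(2a\circ(a\circ b)-(a\circ a)\circ b\big).
\label{quadratic}
\end{equation}
If $a,b\in\fk_2$, then $a\circ b\in U\cap\g_2=\C e$. We write $a\circ b=q(a,b)e$.

The space $U_{2,0}$ contains $F\fk_2\neq 0$ and is stable under complex conjugation, so it contains a non-zero vector $u\in T$. The element $a=Eu\in\fk_2$ satisfies $[a,f]=-2u$, hence
$$B(a\circ a,f)=\tfrac12B([a,f],[a,f])=2\langle u,u\rangle\neq 0 .$$
After rescaling $a$ we may thus assume that $a\circ a=e$. Let $x=e\pm a$, so that $x\circ x=2x$. For $b=\beta e+b'$, with $\beta\in\C$ and $b'\in\fk_2$, we find
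$$x\circ b=\beta x+b'\pm q(a,b')e,\qquad x\circ(x\circ b)-x\circ b=(\beta\pm q(a,b'))x.$$
By (\ref{quadratic}), both $e+a$ and $e-a$ are extremal.
\hfill$\Box$

\begin{theorem}\label{dense}
Every Riemannian triple system has a dense locally finite subsystem.
\end{theorem}
{\bf Proof.} We first show that a non-flat $T$ has a non-zero locally finite ideal. A non-zero curvature tensor has a non-zero sectional curvature. By Remark \ref{dual} we may assume that this curvature is positive, and then Theorem \ref{existence} provides a minimal tripotent.

Let $\fa$ be the subalgebra of $\g$ generated by all extremal elements. It is locally finite by Proposition \ref{ZK}, and it is invariant under all linear and anti-linear automorphisms of $\g$. By Lemma \ref{extremal} it contains $e$, hence also $f=\sigma(e)$ and $h$. Let $y\in\g_j$ with $j\neq 0$. Then $\ad y$ is nilpotent, so that $\fa$ contains $\exp(\ad y)h=h-jy$. Thus $y\in\fa$.

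Let $\fj\subset\fa$ be the subalgebra generated by the $\g_j$ with $j\neq 0$. It is normalized by $\g_0$, hence it is an ideal of $\g$. It follows that $I=\fj\cap T$ is an ideal of $T$. It is non-zero, because $\fj$ contains $e$ and $\bar e=-f$. A finite subset of $I$ generates a finite-dimensional subalgebra of $\fj$, whose intersection with $T$ is a finite-dimensional subsystem. Hence $I$ is locally finite.

Now let $T$ be arbitrary. By Zorn's lemma there is a maximal family $\{I_\alpha\}$ of pairwise orthogonal non-zero locally finite ideals. The orthogonal complement $T'$ of their sum is a closed ideal, and by Remark \ref{ideals} its ideals are ideals of $T$. By maximality and the first part of the proof, $T'$ is flat. By Remark \ref{ideals} again, the dense subspace $T'+\sum_\alpha I_\alpha$ is a locally finite subsystem.
\hfill$\Box$

\begin{proposition}\label{splitting}
If a Riemannian triple system $T$ has a dense locally finite subsystem, then statement $(a)$ of Theorem \ref{main} holds for $T$.
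\end{proposition}
{\bf Proof.} Let $\mathcal S$ be the set of finite-dimensional subsystems of the given dense subsystem. It is directed by inclusion. By Cartan's theorem \cite[Chapter V]{He2}, every $S\in\mathcal S$ is an orthogonal sum of ideals $S_0\oplus S_+\oplus S_-$, which are respectively flat, of compact type and of non-compact type.

We claim that $S\subset S'$ implies $S_\pm\subset S'_\pm$. By duality it is enough to consider $S_+$. For a vector $x$, let $J_x$ be the self-adjoint operator $y\mapsto[x,y,x]$. The projection $\pi:S_+\to S'_0\oplus S'_-$ is a homomorphism, so $\pi J_x=J_{\pi(x)}\pi$ for $x\in S_+$. Now $J_x\geq 0$ on $S_+$, while $J_{\pi(x)}\leq 0$ on $S'_0\oplus S'_-$. Hence $\pi$ annihilates the eigenvectors of $J_x$ with non-zero eigenvalue, that is, $\pi(J_xS_+)=0$.

It remains to see that the subspaces $J_xS_+$ span $S_+$. If $y\in S_+$ is orthogonal to all of them, then in $\Lie S_+$ we have $B(D(x,y),D(x,y))=\langle J_xy,y\rangle=0$ for all $x\in S_+$. On $\fk(S_+)$ the form $B$ is non-negative and non-degenerate, hence positive definite. Thus $D(x,y)=0$ on $S_+$. By (\ref{pair}), $y$ is central in $S_+$, so $y=0$. This proves the claim.

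Let $T_\pm$ be the closure of the union of the $S_\pm$, $S\in\mathcal S$. By the claim and the continuity of the bracket, $T_+$ and $T_-$ are orthogonal closed ideals, and the sums (\ref{operator}) are non-negative on $T_+$ and non-positive on $T_-$. Since $S_\pm=[S_\pm,S_\pm,S_\pm]$, the subspace $[T_\pm,T_\pm,T_\pm]$ is dense in $T_\pm$, so $T_\pm$ has zero center. Finally, $[S,S,S]=S_+\oplus S_-$. Hence the closure of $[T,T,T]$ is $T_+\oplus T_-$, and its orthogonal complement is the center of $T$.
\hfill$\Box$

\medskip

A {\it Hilbert--Lie algebra} is a real Hilbert space with a bounded Lie bracket for which the scalar product is invariant. We recall the structure of these algebras, which is due to Schue \cite{S}, and to \cite{CGM} and \cite{Nh2} in the non-separable case. An account of all the statements below is given in \cite[Section 1]{Nb}.

\begin{proposition}\label{schue}
\begin{itemize}
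\item[(a)] A Hilbert--Lie algebra with zero center is the Hilbert sum of its topologically simple closed ideals.
\item[(b)] An infinite-dimensional topologically simple Hilbert--Lie algebra is isomorphic, up to rescaling of the scalar product, to $\fu_2(\cH)$, where $\cH$ is a Hilbert space over $\K=\R$, $\C$ or $\HH$.
\item[(c)] Every automorphism of this Hilbert--Lie algebra has the form $x\mapsto sxs^{-1}$, where $s$ is a unitary operator on $\cH$ or, if $\K=\C$, a unitary or anti-unitary one.
\end{itemize}
\end{proposition}

\begin{proposition}[{\rm cf.\ \cite{D}}]\label{compact}
A Riemannian triple system $T$ of compact type is a Hilbert sum of simple closed ideals, each of which is, up to rescaling, in the list of Theorem \ref{main}$(c)$.
\end{proposition}
{\bf Proof.} The form $B$ is now positive definite on $\Lie T$. We show that the Lie bracket is bounded for the corresponding norm. Let $C$ be the norm of the triple bracket, and let $\|X\|_\infty$ be the operator norm of $X\in\fk(T)$ on $T$. The definition of $B$ gives
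$$\|D(x,y)\|\leq\sqrt C\,\|x\|\,\|y\|,\qquad\mbox{hence}\qquad\|X\|_\infty\leq\sqrt C\,\|X\|.$$
Let $Y\in\fk(T)$ with $\|Y\|=1$. Writing $Y$ as a finite sum of operators $D(x,y)$ and using (T3), we get $\|(\ad X)^nY\|\leq c\,(2\|X\|_\infty)^n$, with $c$ independent of $n$. Since $\ad X$ is skew-symmetric, $\|(\ad X)^nY\|^2\leq\|(\ad X)^{2n}Y\|$. Iterating this, we obtain $\|[X,Y]\|\leq 2c^{1/n}\|X\|_\infty$ whenever $n$ is a power of $2$. Hence $\|[X,Y]\|\leq 2\sqrt C\,\|X\|$.

Thus the completion $\fu$ of $\Lie T$ is a Hilbert--Lie algebra, and $\theta$ extends to an isometric involution of $\fu$ with $-1$-eigenspace $T$. The center of $\fu$ is zero, being orthogonal to the dense subspace $[T,T]+[T,T,T]$. The involution $\theta$ permutes the simple ideals $\fu_i$ of Proposition \ref{schue}$(a)$, so $T$ is the Hilbert sum of the distinct ideals $T_i=T\cap(\fu_i+\theta\fu_i)$. Each $T_i$ generates a dense subalgebra of $\fu_i+\theta\fu_i$. It is simple, since a splitting of $T_i$ would split $\fu_i+\theta\fu_i$ into two $\theta$-stable closed ideals. If $\fu_i$ is finite-dimensional, then $T_i$ is one of Cartan's systems.

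Otherwise $\fu_i=\fu_2(\cH)$, up to rescaling. If $\theta\fu_i\neq\fu_i$, then $x\mapsto x-\theta(x)$ identifies the system of Example \ref{groups} with $T_i$. If $\theta\fu_i=\fu_i$, then $T_i=\{x\in\fu_2(\cH)~|~sx=-xs\}$, with $s$ as in Proposition \ref{schue}$(c)$. The operator $s^2$ commutes with $\fu_2(\cH)$, hence is a scalar from the center of $\K$. If $\K=\C$ and $s$ is unitary, we rescale $s$ so that $s^2=1$. In the other cases this scalar is real, so $s^2=\pm1$. We have the following possibilities.
\begin{itemize}
\item[-] $s$ is $\K$-linear and $s^2=1$. Then $T_i=M(\cH_1,\cH_2)$, where $\cH_1$ and $\cH_2$ are the eigenspaces of $s$.
\item[-] $\K=\R$ and $s^2=-1$. Then $s$ is a complex structure, and $T_i$ consists of the anti-linear maps $\xi\mapsto x\bar\xi$ with $x^t=-x$. The double commutator becomes (\ref{rect}), and we get $Alt$.
\item[-] $\K=\HH$ and $s^2=-1$. In a suitable orthonormal basis $s$ is the diagonal matrix with entries $i$, and $T_i$ consists of the matrices $xj$ with $x$ complex and $x^t=x$. The double commutator again becomes (\ref{rect}), and we get $Sym$.
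\item[-] $\K=\C$ and $s$ is anti-unitary. Then $s$ is a real or quaternionic structure, and $T_i$ consists of the operators $ix$, where $x$ is self-adjoint and commutes with $s$. We get $Herm$ over $\R$ or $\HH$.
\hfill$\Box$
\end{itemize}

\begin{remark}\label{envelope}\em
For an arbitrary $T$, endow $\Lie T$ with the scalar product equal to $B$ on $T\oplus\fk(T_+)$ and to $-B$ on $\fk(T_-)$. The estimates above, applied to $T_+$ and to the dual of $T_-$, show that the Lie bracket is bounded. Put $a^*=a$ on $T_-$ and $a^*=-a$ on its orthogonal complement. Then $\ad a^*$ is the adjoint of $\ad a$. Thus the completion of $\Lie T$ is a $\Z/2\Z$-graded real $L^*$-algebra, with odd part $T$ and center $T_0$.
\end{remark}

\end{document}
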